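\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\def\side{\operatorname{side}}
\def\Res{\operatorname{Res}}
\def\res{\operatorname{res}}
\def\Crit{\operatorname{Crit}}
\def\Rat{\operatorname{Rat}}
\def\C{{\mathbb C}}
\def\hC{\hat{\mathbb C}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\FF{{\mathcal F}}
\def\GG{{\mathcal G}}
\def\KK{{\mathcal K}}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\vep{\varepsilon}
\def\ka{\kappa}
\def\la{\lambda}
\def\si{\sigma}
\def\om{\omega}
\def\ba{{\mathbf a}}
\def\bb{{\mathbf b}}

\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem*{MainCor}{Corollary}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
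\newtheorem*{Def}{Definition}

\begin{document}

\title{Atypical expanding critical orbits are rare}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for Lebesgue almost every rational map of degree $d \geq 2$, a single critical value with positive upper Lyapunov exponent forces the Julia set to be the whole sphere, and its orbit is then equidistributed with respect to an absolutely continuous invariant measure. Nothing is assumed about the other critical points. We also obtain a sharp rate of recurrence for such orbits.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\Rat_d$ be the space of rational maps of degree $d \geq 2$. For $f \in \Rat_d$ we write $J(f)$ for the Julia set, $\Crit(f)$ for the critical set and $\om(z)$ for the $\om$-limit set of a point $z$. Distances and derivatives on $\hC$ are spherical, and $m$ is normalized area. For a small $\de>0$ put
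\[
r_n(z)=\sup\{ r : \dist(f^k(w),f^k(z)) \leq \de \text{ for all } w \in B(z,r),\ 0 \leq k \leq n \}.
\]

\begin{Def}
The \emph{sensitivity} of $z$ is $\si(f,z)=\limsup_n -\frac1n \log r_n(z)$. The point $z$ is \emph{expanding} if $\si(f,z)>0$.
\end{Def}

By the Schwarz lemma the sensitivity does not depend on $\de$, and $z$ is expanding as soon as some point of its forward orbit has positive \emph{upper} Lyapunov exponent. In particular, the critical points in the Julia set of a Misiurewicz map are expanding.

\begin{Def}
The map $f$ is \emph{stochastic} if $J(f)=\hC$ and $f$ has an ergodic invariant probability measure $\mu_f$, equivalent to $m$, with $\chi_f=\int \log|Df|\,d\mu_f>0$. A point $z$ is then \emph{typical} if, as $n \to \infty$,
\[
\frac1n \sum_{i<n}\de_{f^i(z)} \to \mu_f, \qquad \text{and} \qquad \frac1n \log|Df^n(f^k(z))| \to \chi_f \ \text{ for all large } k.
\]
\end{Def}

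Our main result is the following.

\begin{Main}\label{A}
For Lebesgue almost every $f \in \Rat_d$, if $c$ is an expanding critical point of $f$, then $f$ is stochastic and $c$ is typical. In particular, the orbit of $c$ is dense in $\hC$.
\end{Main}

Let $\Omega(f)$ be the union of the sets $\om(c)$ over the recurrent critical points $c \in J(f)$. Recall that $f$ is \emph{topologically Collet--Eckmann} (TCE) if there are $r>0$ and $\theta<1$ such that all components of $f^{-n}(B(z,r))$, for $z \in J(f)$ and $n\ge1$, have diameter at most $\theta^n$. This class is strictly larger than the class of Collet--Eckmann maps, see \cite{PRS}.

\begin{MainCor}
Almost every $f \in \Rat_d$ has the following properties.
\begin{itemize}
\item[(a)] If $J(f) \neq \hC$, then no critical value has positive upper Lyapunov exponent.
\item[(b)] For every critical point $c \in J(f)$ and every neighborhood $U$ of $\Omega(f)$, the set of $n$ with $f^n(c) \in U$ has density one.
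\item[(c)] If $f$ is TCE and not hyperbolic, then $J(f)=\hC$, the map is Collet--Eckmann, and all its critical points are typical.
\end{itemize}
\end{MainCor}

The Misiurewicz condition keeps critical orbits at a constant distance from the critical set. The next theorem says exactly how far the constant can be relaxed while the condition remains rare.

\begin{Main}\label{B}
Let $\psi(n)$ be a positive non-increasing sequence.
\begin{itemize}
\item[(i)] Suppose that $\sum \psi(n)^2=\infty$. Then for almost every $f \in \Rat_d$, every expanding critical point $c$ and every $c' \in \Crit(f)$, the inequality $\dist(f^n(c),c')<\psi(n)$ holds for infinitely many $n$.
\item[(ii)] Suppose that $\sum \psi(n)^2<\infty$. Then for almost every non-hyperbolic TCE map and all $c,c' \in \Crit(f)$, it holds for only finitely many $n$.
\end{itemize}
\end{Main}

The maps in (ii) form a set of positive measure by \cite{A3}, so the condition in (i) cannot be weakened.

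D. Sands \cite{Sa} proved that Misiurewicz parameters have measure zero in the real quadratic family. M. Aspenberg proved the same in $\Rat_d$ \cite{A1}, and later extended the result to semi-hyperbolic maps \cite{A4}. These two theorems are contained in the case $\Omega(f)=\emptyset$ of part (b) of the Corollary. Aspenberg, M. Bylund and W. Cui showed that slowly recurrent Collet--Eckmann maps with non-empty Fatou set are density points of hyperbolic maps \cite{ABC1}; for the unicritical family see \cite{ABC2}. In all these results, every critical point in the Julia set is controlled at all times. Theorem \ref{A} asks for expansion along one orbit and along a subsequence of times. Part (c) of the Corollary and Theorem \ref{B}(ii) include the statements, expected in \cite{A2} and \cite{A5}, that almost every non-hyperbolic Collet--Eckmann map has $J(f)=\hC$ and is slowly recurrent.

For real unimodal maps, the typicality of the critical orbit and its exponent of recurrence are due to A. Avila and C. G. Moreira \cite{AM1,AM2}; see also \cite{By} and \cite{GS}. F. Bianchi and Y. M. He \cite{BH} prove equidistribution of critical orbits at almost every parameter for the bifurcation measure, which is singular with respect to Lebesgue measure.

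As in \cite{A1}, we work in one-dimensional slices. Given a holomorphic family $f_\la$ and a \emph{marked point}, that is, a holomorphic function $\xi_0(\la)\in\hC$, put $\xi_n(\la)=f_\la^n(\xi_0(\la))$. The \emph{parameter sensitivity} $\si(\la)$ is defined like $\si(f,z)$, with the functions $\xi_k$ in place of the iterates $f^k$; see Section \ref{defs}.

\begin{Main}\label{C}
Let $f_\la$ be a holomorphic family in $\Rat_d$ over a domain in $\C$, with a marked point $\xi_0$. For almost every $\la$ with $\si(\la)>0$, the map $f_\la$ is stochastic and $\xi_0(\la)$ is typical. If $b(\la)$ is another marked point and $\psi$ is as in Theorem \ref{B}(i), then for almost every such $\la$ we have $\dist(\xi_n(\la),b(\la))<\psi(n)$ infinitely often.
\end{Main}

Theorem \ref{A} follows from Theorem \ref{C}, Fubini's Theorem and a transversality statement, Proposition \ref{transv}.

We do not prove that, for almost every map, \emph{all} critical points in the Julia set are recurrent. For those of sensitivity zero we only obtain part (b) of the Corollary. In Theorem \ref{C}, the condition $\si(\la)>0$ cannot be replaced by non-normality of $(\xi_n)$ at $\la$. To see this, take $\xi_0(\la)=\la$ and a constant family given by a polynomial whose Julia set has positive area \cite{BCh}.

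The transversality argument uses the push-forward of quadratic differentials, following W. Thurston, A. Epstein \cite{Ep} and G. Levin \cite{Le}, who treated summable critical values. It ends with a line field argument in the manner of \cite{Mc}. Constructing an invariant measure from times of expansion is an idea familiar in phase space, see \cite{ABV,Bu}. Following a parameter from one large scale to the next goes back to Benedicks and Carleson \cite{BC}. Here the waiting times are only known to be integrable, and a martingale argument replaces their large deviation estimates.

\section{Some definitions}\label{defs}

Let $f_\la$ be a holomorphic family over a ball in $\C^l$, with a marked point $\xi_0$. All our statements are local in $\la$, so we may fix $A \geq 2$ with
\[
\dist(f_\la(z),f_{\la'}(z')) \leq A(\dist(z,z')+|\la-\la'|).
\]
Fix small constants $\de \leq 1/(20A)$ and $\rho_* \leq \de/(2A)$. The letter $C$ denotes constants which may change from line to line, and $D(z,r)$ is a Euclidean disk. We use the Schwarz lemma in the following form. If a holomorphic map $\varphi$ on $B(0,R) \subset \C^l$ stays within distance $t \leq 1/2$ of $\varphi(0)$, then
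\begin{equation}\label{schwarz}
\dist(\varphi(w),\varphi(0)) \leq 2t|w|/R .
\end{equation}

Let $\rho_n=\rho_n(\la)$ be the largest $\rho \leq \rho_*$ such that $\dist(\xi_k(\la'),\xi_k(\la)) \leq \de$ whenever $|\la'-\la|<\rho$ and $k \leq n$. Put
\[
\si(\la)=\limsup_{n\to\infty} -\tfrac1n\log\rho_n(\la).
\]
By (\ref{schwarz}), a change of $\de$ or $\rho_*$ changes $\rho_n$ by a bounded factor, and so does not affect $\si(\la)$. The sensitivity $\si(f,z)$ is the special case of a constant family with $\xi_0(w)=z+w$ in a chart. On $B(\la,\rho_n)$ the function $\xi_{n+1}$ stays within $2A\de$ of $\xi_{n+1}(\la)$. Hence
\begin{equation}\label{step}
\rho_n/(4A) \leq \rho_{n+1} \leq \rho_n .
\end{equation}

\begin{Def}
Let $\eta>0$ and $L \geq 1$. An integer $k$ is an \emph{$(\eta,L)$-time} for $\la$ if $\rho_{k+j} \leq e^{-\eta j}\rho_k$ for $1 \leq j \leq L$. The \emph{rescaled map} at this time is $\varphi(\zeta)=\xi_k(\la+\rho_k\zeta)$, $|\zeta|<1$.
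\end{Def}

At such a time, $\xi_{k+1}$ reaches distance $\de$ from $\xi_{k+1}(\la)$ on the sphere of radius $\rho_{k+1}$. So the rescaled map belongs to the family $\KK_\eta$ of holomorphic maps of the unit ball which stay within $\de$ of $\varphi(0)$ and satisfy
\[
\max_{|\zeta| \leq e^{-\eta}} \dist(\varphi(\zeta),\varphi(0)) \geq \de/(2A).
\]
This family is \emph{compact and contains no constant map}. Note that we needed no information about the distance from the orbit to the critical set.

The next lemma is a form of Pliss' lemma.

\begin{Lem}\label{pliss}
Let $0<a_1<a_2$ and $\eta=(a_2-a_1)/3$. There is $\theta>0$ such that if $\rho_n \leq e^{-a_2n}$, and $n$ is large in terms of $a_1,a_2,A,\rho_0$, then at least $\theta n$ integers $k \leq n$ are $(\eta,\theta n)$-times with $e^{-a_2n} \leq \rho_k \leq e^{-a_1n}$.
\end{Lem}

\begin{proof}
Let $k_i$ be the first index with $\rho_k \leq e^{-a_in}$. By (\ref{step}), the sequence $s_k=-\log\rho_k-\eta k$ has increments at most $\log 4A$, and $s_{k_2}-s_{k_1} \geq \eta n$. For each $y \in [s_{k_1},s_{k_2})$ consider the last $k \leq k_2$ with $s_k \leq y$. This gives at least $\eta n/\log 4A$ indices $k \in [k_1,k_2)$ such that $s_j \geq s_k$ for $k \leq j \leq k_2$. Take the first half of them.
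\end{proof}

Let $Z_\eta(f)$ be the set of points $z$ such that for every $j \geq 1$ there are $z'$ and $i \leq j$ with
\[
\dist(z,z') \leq e^{-\eta j} \quad\text{and}\quad \dist(f^i(z),f^i(z')) \geq \de .
\]
This set is closed. Its points have sensitivity at least $\eta$, so it lies in $J(f)$.

\begin{Lem}\label{limit}
Let $k_n$ be an $(\eta,L_n)$-time for $\la_n$, where $L_n \to \infty$, $\rho_{k_n}(\la_n) \to 0$ and $f_{\la_n} \to f$. The marked family may depend on $n$, with $A$ and $\de$ fixed. Then all limit points of $\xi_{k_n}(\la_n)$ lie in $Z_\eta(f)$.
\end{Lem}

\begin{proof}
Fix $j$ and write $k=k_n$. There are $1 \leq i \leq j$ and $\la'$ with $|\la'-\la_n|=\rho_{k+j}$ such that $\dist(\xi_{k+i}(\la'),\xi_{k+i}(\la_n))=\de$. By (\ref{schwarz}), $\dist(\xi_k(\la'),\xi_k(\la_n)) \leq e^{-\eta j}$. Let $n \to \infty$.
\end{proof}

\section{Expansion}\label{expansion}

We say that $f$ has \emph{no critical relations} if its critical points are simple, have infinite orbits, and are not mapped to critical points by any positive iterate. The other maps lie in countably many algebraic subsets of $\Rat_d$. These subsets are proper, as the following example shows. Let $g$ have simple critical points and finite critical values, and let $g(a)$ be a finite regular value. For small $\vep$, the map $a+\vep g$ is a univalent contraction of a disk about $a$. This disk contains all its critical values, and none of them is fixed. Hence almost every map has no critical relations.

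\begin{Prop}\label{transv}
Suppose that $f$ has no critical relations and that $c$ is an expanding critical point of $f$. Then the marked point $c(g)$, for $g$ near $f$ in $\Rat_d$, has positive parameter sensitivity at $f$.
\end{Prop}

We need two lemmas before the proof.

\begin{Lem}\label{psh}
Let $u$ be plurisubharmonic in the unit ball of $\C^l$, with $|u| \leq 1$, and let $0<t<1/4$. For all $\la \in B(0,1/2)$ outside a set of measure at most $C\sqrt t$, we have $u \leq u(\la)+C\sqrt t$ on $B(\la,t^2)$.
\end{Lem}

\begin{proof}
Let $u_t(\la)$ be the mean of $u$ over $B(\la,t)$. Then $u_t \geq u$, the function $u_t$ is $(C/t)$-Lipschitz, and $\int_{B(0,1/2)}(u_t-u) \leq Ct$. Discard the set where $u_t-u>\sqrt t$.
\end{proof}

\subsection{Quadratic differentials}
After a conjugation, $S=\{0,1,\infty\}$ contains no critical point of $f$. All quadratic differentials below are meromorphic on $\hC$ with at most simple poles, and $\|q\|=\int|q|$. The residue of $q$ at $x$ is the covector $u \mapsto \Res_x(qu)$. We write $\al[x]$ for a covector $\al$ at $x$, and $\res q$ for the formal sum of the residues of $q$.

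For a finite sum $\ba$ of covectors there is a unique differential $q_\ba$ such that $\res q_\ba-\ba$ is supported on $S$. It depends linearly on $\ba$, and
\[
q_{dz[x]}=\frac{x(x-1)}{z(z-1)(z-x)}\,dz^2 .
\]
From this formula we get, for $x\in\hC$ and for $y,y',z$ near $c$,
\begin{equation}\label{kernel}
\begin{gathered}
\|q_{\al[x]}\| \leq C|\al|, \qquad |q_{\al[x]}(z)| \leq \frac{C|\al|}{\dist(z,x)}, \\
\|q_{dz[y]-dz[y']}\| \leq C|y-y'|\log\frac1{|y-y'|}.
\end{gathered}
\end{equation}

Let $g$ be close to $f$, with critical points $c_j$ and critical values $v_j$. We write $c=c(g)$ and $v=g(c)$ for the marked ones. The push-forward $g_*$ does not increase the norm. A residue $\al$ of $q$ at a non-critical point $x$ contributes $\al\circ Dg(x)^{-1}$ to the residue of $g_*q$ at $g(x)$. The critical point $c_j$ contributes the covector $\be_j(u)=\Res_{c_j}(q\,g^*u)$ at $v_j$. There are no other contributions. If $q$ is holomorphic at $c$, then the corresponding $|\be_c|$ is comparable to $|q(c)|$.

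A tangent vector $\dot g$ to $\Rat_d$ at $g$ determines the vector field $X=Dg^{-1}\dot g$, which has at most simple poles at the $c_j$. Dots denote derivatives in the direction $\dot g$. Let $y_0,\dots,y_N$ be an orbit depending on $g$, with $y_0,\dots,y_{N-1}$ non-critical, and let $\al_k=\al_{k+1}\circ Dg(y_k)$ be covectors along it. Since $\dot y_{k+1}=Dg(\dot y_k+X(y_k))$,
\begin{equation}\label{chain}
\sum_{k<N}\al_k(X(y_k))=\al_N(\dot y_N)-\al_0(\dot y_0).
\end{equation}

\begin{Lem}\label{dual}
Let $\ba=\ba'+\al[c]$, where $\ba'$ is supported outside $\Crit(g)$, and let $\om$ be a covector at $v$. Suppose that
\[
|\ba'(X)-\al(\dot c)+\om(\dot v)| \leq \vep|\dot g| \quad\text{for all } \dot g .
\]
Then $q=q_\ba$ satisfies $|\be_c-\om| \leq C\vep$ and
\[
\|q-g_*q\| \leq \|q_{\ba-g_*\ba'-\om[v]}\|+C\vep .
\]
The constant is uniform for $g$ near $f$.
\end{Lem}

\begin{proof}
Put $\bb=\res q-\ba$. If $X$ is a holomorphic vector field on $\hC$, then $\dot v=0$ and $\dot c=-X(c)$, so $|\ba(X)| \leq C\vep|X|$. The residue theorem gives $\bb(X)=-\ba(X)$. As $X$ can be prescribed on $S$, we obtain $|\bb| \leq C\vep$.

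Now let $\dot g$ be arbitrary. In local coordinates at $c_j$, the field $X-\dot v_j/g'$ is holomorphic, with value $\dot g'(c_j)/g''(c_j)=-\dot c_j$. The residue theorem for $qX$ therefore reads
\[
\ba'(X)+\bb(X)-\al(\dot c)+\sum_j\be_j(\dot v_j)=0 .
\]
So $|\sum_j\be_j(\dot v_j)-\om(\dot v)| \leq C\vep|\dot g|$. The vectors $\dot g$ are the sections of a line bundle of degree $2d$, so their values $\dot v_j$ at the $2d-2$ points $c_j$ can be prescribed, with uniform bounds. Hence $\be_c-\om$ and all the other $\be_j$ are $O(\vep)$. Thus $\res(q-g_*q)$ differs from $\ba-g_*\ba'-\om[v]$ by covectors of total size $O(\vep)$, and (\ref{kernel}) applies.
\end{proof}

\subsection{Proof of Proposition \ref{transv}}
Suppose that the parameter sensitivity is zero. We shall construct almost invariant quadratic differentials, and from them an invariant line field which cannot exist.

Put $x_k(g)=g^k(c(g))$. Let $r_k(g)$ be the radii of Section \ref{defs} for the constant family $g$ and the marked point $c(g)+w$, at $w=0$. There is $\si_0>0$ with $r_n(f) \leq e^{-2\si_0n}$ for infinitely many $n$. We consider only such $n$, and write $P$ for any quantity of size $e^{o(n)}$.

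\smallskip
\emph{Step 1: choice of a nearby map.}
By our assumption and (\ref{schwarz}), there is a ball $U=B(f,R)$ with $R \to 0$ and $1/R \leq P$, on which $\dist(x_k(g),x_k(f)) \leq \de/4$ for $k \leq n$. For $g \in U$ and $k \leq n$, let $\tilde r_k(g)$ be the largest $r \leq \rho_*$ such that
\[
g^i(c(g)+w) \in B(x_i(f),\de/2) \quad\text{for all } i \leq k \text{ and } |w|<r .
\]
By (\ref{schwarz}), $r_k/10 \leq \tilde r_k \leq r_k$. The pairs $(g,w) \in U\times D(0,\rho_*)$ satisfying these inclusions form a pseudoconvex set, so $-\log\tilde r_k$ is plurisubharmonic. For each $1 \leq k \leq n$ with $x_k(f) \in B(c(f),\de)$, the function $\max\{\log|x_k(g)-c(g)|,-\si_0n\}$ is plurisubharmonic too. All these functions are bounded in modulus by $Cn$.

Apply Lemma \ref{psh} to each of them, with $t=n^{-4}$. The exceptional sets have total relative measure $O(1/n)$. On the other hand, by the sub-mean inequality, $-\log\tilde r_n \geq \frac32\si_0n$ on a fixed proportion of $B(f,R/2)$. So we can choose $g=g_n \in B(f,R/2)$ without critical relations such that $r_n(g) \leq e^{-\si_0n}$ and, for all $\tilde g \in B(g,Rn^{-8})$,
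\begin{align}
r_k(\tilde g) &\geq r_k(g)/30, \label{good1}\\
|x_k(\tilde g)-c(\tilde g)| &\leq 3\max\{|x_k(g)-c(g)|,e^{-\si_0n}\} \label{good2}
\end{align}
for the respective ranges of $k$. From now on $c,v,x_k,r_k$ refer to $g$.

\smallskip
\emph{Step 2: choice of two scales.}
Lemma \ref{pliss} gives a $(\si_0/6,1)$-time $N \leq n$ with $r_N \leq e^{-\si_0n/2}$. By the three circles theorem there is $\Gamma \geq 1$ such that, for all small $t$, every $\varphi \in \KK_{\si_0/6}$ has $|D\varphi| \geq t^\Gamma$ somewhere in $|\zeta| \leq t$. Put $\ga=\si_0/(4\Gamma+8)$.

The number of $k \leq n$ with $|x_k-c| \leq e^{-\ga n}$ is bounded independently of $n$, by an argument of Przytycki \cite{Pr}. Indeed, suppose that $k$ and $k+p$ are two such indices with $p \leq \ga n/(2\log A)$. The first $p$ images of $D(c,2e^{-\ga n})$ then have diameter $O(e^{-3\ga n/2})$, and $g^p$ maps this disk into itself. This gives $r_n \geq e^{-\ga n}$, which is false.

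Passing to a subsequence, we therefore find a fixed interval in $[\ga,2\ga]$, of length $3\ga'>0$, containing none of the numbers $-\frac1n\log|x_k-c|$, $1 \leq k \leq n$. Apply Lemma \ref{pliss} to its middle third. We get an $(\eta,\theta n)$-time $\ell \leq n$, with $\eta,\theta$ fixed, such that $s=r_\ell$ satisfies $e^{-2\ga n} \leq s \leq e^{-\ga n}$ and
\begin{equation}\label{gap}
|x_k-c| \notin (se^{-\ga'n},se^{\ga'n}) \quad\text{for } 1 \leq k \leq n .
\end{equation}
By the choice of $\ga$,
\begin{equation}\label{scales}
s/r_N \geq s^\Gamma/r_N \geq e^{4\ga n}.
\end{equation}

\smallskip
\emph{Step 3: an almost invariant differential.}
We claim that there are a differential $q=q(z)dz^2$ and a point $y$ with $|y-c|=o(s)$ such that $H(z)=(z-y)q(z)$ is holomorphic and bounded by $e^{Cn}$ in $D(c,se^{\ga'n}/4)$, and
\begin{equation}\label{almost}
M:=\max_{|z-c| \leq s}|H(z)| \geq 1, \qquad \|q-g_*q\| \leq Pe^{-\ga'n}sM .
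\end{equation}

Suppose first that $|x_p-c| \leq se^{-\ga'n}$ for some $1 \leq p \leq n$, and take the least such $p$. Let $\al_p=dz$ at $x_p$ and pull it back to covectors $\al_k$ at $x_k$. In Lemma \ref{dual} take
\[
\ba'=\sum_{1 \leq k<p}\al_k[x_k], \qquad \al=dz, \qquad \om=\al_1 .
\]
By (\ref{chain}), the expression to be estimated there is $\dot x_p-\dot c$. By (\ref{good2}) and Cauchy's estimate we may take $\vep=Pse^{-\ga'n}$. Moreover $\ba-g_*\ba'-\om[v]=dz[c]-dz[x_p]$. So (\ref{kernel}) gives $\|q-g_*q\| \leq Pse^{-\ga'n}$. With $y=c$ we have $H(c)=1$, and (\ref{almost}) follows.

Suppose next that there is no such $p$. By the choice of $\Gamma$ there is $w$ with $|w| \leq sr_N$ and $|Dg^N(c+w)| \geq s^\Gamma/(Cr_N) \geq 1$. Put $y=c+w$ and $y_k=g^k(y)$. The points $y_0,\dots,y_{N-1}$ are not critical. By (\ref{schwarz}), $\dist(y_k,x_k) \leq 2\de s$ for $k \leq N$. Let $\al_N$ be a unit covector at $y_N$ and pull it back, so that $|\al_0| \geq 1$. In Lemma \ref{dual} take
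\[
\ba'=\sum_{0 \leq k<N}\al_k[y_k], \qquad \al=\om=0 .
\]
Keep $w$ fixed and vary the map. By (\ref{good1}), the point $y_N$ stays within $2\de$ of $x_N(f)$ on $B(g,Rn^{-8})$, so $|\dot y_N| \leq P|\dot g|$. By (\ref{chain}) we may take $\vep=P|\al_0|$. Since $\ba-g_*\ba'=\al_0[y_0]-\al_N[y_N]$, we get
\[
\|q-g_*q\| \leq P|\al_0| \quad\text{and}\quad |q(c)| \leq P|\al_0| .
\]
Thus $|H(c)| \leq P|w||\al_0|=o(|\al_0|)$, while $|H(y)|$ is comparable to $|\al_0|$. The Schwarz lemma gives $M \geq |\al_0|s/(C|w|) \geq |\al_0|/(Cr_N)$. Now (\ref{almost}) follows from (\ref{scales}).

In both cases, (\ref{gap}) shows that $y$ is the only pole of $q$ in $D(c,se^{\ga'n}/2)$. Since $|\al_k| \leq CA^n$, the bound $|H| \leq e^{Cn}$ follows from (\ref{kernel}). The claim is proved.

\smallskip
\emph{Step 4: a line field.}
The logarithm of the maximum of $|H|$ on $|z-c|=t$ is convex in $\log t$. It grows by at most $Cn$ between $t=s$ and $t=se^{\ga'n}/4$. Hence $|H| \leq CM$ on $D(c,2s)$, and along a subsequence $H(c+s\zeta)/M$ converges to a holomorphic function $H_\infty \not\equiv 0$. In the coordinate $\zeta$, the differentials $q/(sM)$ converge in $L^1$ of the unit disk to $q_\infty=H_\infty(\zeta)d\zeta^2/\zeta$. We may also assume that $\varphi_n(\zeta)=g^\ell(c+s\zeta)$ converges to some $\varphi \in \KK_\eta$. By Lemma \ref{limit}, $\varphi(0) \in J(f)$.

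Consider the Beltrami differential $\nu_n=\bar q/|q|$. For every fixed $j$,
\begin{align*}
\frac12\int|q|\,\bigl|(g^{\ell+j})^*\nu_n-\nu_n\bigr|^2
&=\operatorname{Re}\int\nu_n\,(q-g_*^{\ell+j}q) \\
&\leq (n+j)\|q-g_*q\|=o(sM).
\end{align*}
Restricting the first integral to $D(c,s)$, we see that $(g_n^j\circ\varphi_n)^*\nu_n$ converges in measure to $\bar q_\infty/|q_\infty|$ on the unit disk.

Choose $j$ so that $\Phi=f^j\circ\varphi$ maps $D(0,1/2)$ onto a neighborhood of $J(f)$. Using local inverse branches of $\Phi$ and of $f\circ\Phi$, we find that $\nu_n$ converges in measure on the images of $D(0,1/2)$ under these two maps. The limit $\nu$ has modulus one, is continuous outside a finite set, and satisfies
\[
\Phi^*\nu=\bar q_\infty/|q_\infty|=(f\circ\Phi)^*\nu .
\]
So $f^*\nu=\nu$ almost everywhere near $J(f)$.

Let $\Sigma$ be the finite set of points of $J(f)$ near which $\nu$ has no continuous representative. For non-critical $z \in J(f)$ we have $z \in \Sigma$ if and only if $f(z) \in \Sigma$. The point $c(f)$ lies in $J(f)$, and $\overline{f'}/f'$ has no limit there. So either $c(f)$ or its image lies in $\Sigma$. Since there are no critical relations, $\Sigma$ contains the backward orbit of $c(f)$ in the first case, and the forward orbit of the critical value in the second. Both are infinite. This contradiction proves the proposition. \qed

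\begin{Cor}\label{line}
In the situation of Proposition \ref{transv}, fix an affine chart of $\Rat_d$ containing $f$. There is a vector $e$ with Gaussian rational coordinates such that, in the family $f+\la e$, the marked point $c$ has $\si(0)>0$.
\end{Cor}

\begin{proof}
By Lemma \ref{pliss}, the full family has infinitely many $(\eta,1)$-times $k$ with $\rho_k \leq e^{-ak}$, for some $a,\eta>0$. Along a subsequence the rescaled maps converge to a non-constant map. Choose $e$ so that the limit is non-constant in the direction $e$. By (\ref{schwarz}), the radii of the one-parameter family are at most $C\rho_k$ along this subsequence.
\end{proof}

\section{The invariant measure}

In this and the next two sections the parameter $\la$ is one-dimensional. Fix a small dyadic square $Q_*$, and regard normalized area on it as a probability $\P$. For a square $Q$, let $3Q$ be the concentric square with three times the side. Let $Q_k(\la)$ be the largest dyadic square $Q \subset Q_*$ containing $\la$ such that
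\begin{equation}\label{bowen}
\diam\xi_i(3Q) \leq \de \quad\text{for all } i \leq k .
\end{equation}
These squares form a refining sequence of partitions. Let $\FF_k$ be the corresponding filtration. By (\ref{schwarz}), $\rho_k/24 \leq \side Q_k \leq \rho_k$ as soon as $\rho_k \leq \side Q_*$.

We use the following consequence of the strong law for bounded martingale differences. If $(\GG_i)$ is a filtration and $0 \leq X_i \leq 1$, then for every $L$, almost surely,
\begin{equation}\label{lln}
\frac1n\sum_{i\le n}\bigl(\E(X_i|\GG_{i+L})-\E(X_i|\GG_i)\bigr) \to 0 .
\end{equation}

\begin{Prop}\label{acip}
For almost every $\la$ with $\si(\la)>0$, the map $f_\la$ is stochastic.
\end{Prop}

\begin{proof}
Let $u$ range over a countable set of Lipschitz functions which is dense in $C(\hC,[0,1])$, and let $\ka>0$ be rational. Put $X_k=u(\xi_k)$ where $\diam\xi_k(Q_k) \geq \ka$, and $X_k=0$ elsewhere. Fix $\la$ with $\si(\la)>0$ at which (\ref{lln}) holds, for the filtration $\FF_k$ and all $u,\ka,L$. Write $f=f_\la$.

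For infinitely many $n$, Lemma \ref{pliss} provides a set $I_n \subset [0,n]$ of at least $\theta n$ integers which are $(\eta,\theta n)$-times with exponentially small radii. Pass to a subsequence along which
\[
\frac1n\sum_{k \in I_n}\de_{\xi_k(\la)} \to \nu, \qquad \frac1n\sum_{k \leq n}\de_{\xi_k(\la)} \to \mu' .
\]
Then $\mu'$ is invariant and $0 \neq \nu \leq \mu'$. By Lemma \ref{limit}, $\nu$ is carried by $Z=Z_\eta(f)$.

Since $\KK_\eta$ is compact, there is $\ka$ with $\diam\xi_k(Q_k) \geq \ka$ for all $k \in I_n$. For these $k$ and fixed $L$ we also have $\diam\xi_k(Q_{k+L}) \leq Ce^{-\eta L}$. Applying (\ref{lln}) and letting $L \to \infty$, we get
\[
\int u\,d\nu \leq \sup_k\E(X_k|\FF_k)(\la).
\]
After rescaling the squares, the maps $\xi_k|_{3Q_k}$ with $\diam\xi_k(Q_k) \geq \ka$ lie in a compact family of non-constant maps. On the middle square they have bounded valence, and the set where their derivative is less than $t$ has area tending to $0$ uniformly as $t \to 0$. So the right-hand side tends to $0$ with $\int u\,dm$. Hence $\nu \ll m$.

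Both $f$ and $f^{-1}$ preserve null sets, so the absolutely continuous part of $\mu'$ is invariant. Normalizing it, we get an invariant probability $\mu \ll m$ with $\mu(Z)>0$.

Next we use a standard density argument, cf. \cite{Ly}. Let $Y$ be measurable with $f(Y) \subset Y$ and $m(Y\cap Z)>0$, and take a density point $z \in Y\cap Z$. By Lemmas \ref{pliss} and \ref{limit}, suitable iterates of $f$ on shrinking disks about $z$ converge, after rescaling, to a non-constant map $\varphi$ with $\varphi(0) \in J(f)$. So $Y$ has full measure in a neighborhood of $\varphi(0)$, and hence in $\hC$ by Montel's Theorem. Apply this to $J(f)$, to the set where $d\mu/dm>0$, and to completely invariant sets. It follows that $J(f)=\hC$ and that $\mu$ is equivalent to $m$ and ergodic.

Finally, suppose that $\int\log|Df|\,d\mu \leq 0$. By the ergodic theorem there is $N$ with $\int\log^+|Df^N|\,d\mu<\eta N/2$. For small $\de'$, the maximum $G(z)$ of $\log^+|Df^N|$ over the closed ball of radius $\de'$ about $z$ satisfies the same inequality. We may assume that $A^N\de'<\de$. For almost every $z$ there is $i<N$ such that the averages of $G$ along the points $f^{i+jN}(z)$ converge to a number less than $\eta N/2$. The ball of radius $e^{-\eta n/2}/C(z)$ about $z$ then stays within $\de'$ of the orbit at all times $i+jN \leq n$. So $\si(f,z) \leq \eta/2$ almost everywhere, contradicting $\mu(Z)>0$.
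\end{proof}

\begin{Def}
Let $r>0$ and $K>1$. An integer $\ell \geq 1$ is an \emph{$(r,K)$-escape time} for $(f,z)$ if $|Df^\ell(z)|>K$ and $f^\ell$ has an inverse branch $h$ on a neighborhood of $B=\overline{B(f^\ell(z),r)}$ such that $h(f^\ell(z))=z$ and $\diam f^i(h(B))<1/4$ for $0 \leq i \leq \ell$. The least such $\ell$ is denoted by $\tau_f^{r,K}(z)$.
\end{Def}

These conditions are open in $(f,z)$, so $\tau$ is jointly measurable.

We use two known results. By Dobbs \cite{Do}, a stochastic map has an induced Markov map with integrable return time. That is, there are a topological disk $U$, disjoint disks $U_i \Subset U$ covering almost all of $U$, and integers $R_i$ with $\sum R_i\,m(U_i)<\infty$, such that $F=f^{R_i}$ maps $U_i$ conformally onto $U$. The map $F$ is uniformly expanding, and its iterates have uniformly bounded distortion. By Przytycki and Rivera-Letelier \cite{PRL}, if $f$ is also TCE, then $F$ can be chosen so that $\sum_{R_i>t}m(U_i)$ decays exponentially. (Their induced map is defined on finitely many disks, and one takes its first return to one of them.)

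\begin{Lem}\label{tail}
Let $f$ be stochastic. For all small $r$ and all $K$, the function $\tau_f^{r,K}$ is $m$-integrable. If $f$ is also TCE, then $m(\tau_f^{r,K}>t)$ decays exponentially.
\end{Lem}

\begin{proof}
The inverse branches of iterates of $f$ on $U$ form a normal family. So for small $r$, every closed ball of radius $r$ centered in $U_1$ lies in $U$, and its images under all these branches have diameter less than $1/4$. Choose $M$ with $f^M(U)=\hC$, and $k_0>M$ with $|DF^k|>KA^M$ for $k \geq k_0$. For $z \in U$ let $k \geq k_0$ be least with $F^k(z) \in U_1$, and let $R(z)$ be the corresponding number of iterates of $f$.

By bounded distortion, conditionally on the previous branches, the next branch is $U_i$ with probability comparable to $m(U_i)$. So $k$ has an exponential tail and $R$ is integrable. In the TCE case $R$ has an exponential tail. Finally $\tau_f^{r,K}(f^M(z)) \leq R(z)$, whence $m(\tau_f^{r,K}>t) \leq A^{2M}m(R>t)$.
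\end{proof}

\section{A distortion lemma}

We say that $Q=Q_n(\la)$ is \emph{$\ka$-regular} at time $n$ if $|D\xi_n| \geq \ka/\side Q$ on $Q$. By (\ref{bowen}) and compactness, $\xi_n$ then has bounded valence on $Q$. Hence
\begin{equation}\label{density}
\P(\xi_n \in Y \mid Q) \leq C(\ka)\,m(Y) \quad\text{for all measurable } Y \subset \hC .
\end{equation}

The first and second derivatives of $(\la,z) \mapsto f_\la^i(z)$ are bounded by $A_1^i$ for some $A_1>1$. Fix $\vep>0$ with $A_1^\vep \leq \sqrt2$. If $\side Q=2^{-j}$ and $\la,\la_* \in Q$, then
\begin{equation}\label{freeze}
\dist(\xi_{n+i}(\la),f_{\la_*}^i(\xi_n(\la))) \leq C2^{-j/2} \quad\text{for } i \leq \vep j .
\end{equation}
The next lemma says that escape times of the frozen map $f_{\la_*}$ reproduce regularity, with no loss in $\ka$.

\begin{Lem}[Distortion Lemma]\label{dist}
There is an absolute constant $c_0>0$ such that the following holds if $\de \leq c_0r$, $\ka \leq c_0\de r$, and $K$ and $j$ are large enough. Let $Q=Q_n(\la)$ be $\ka$-regular at time $n$, with side $2^{-j}$. Let $\la_* \in Q$, and let $\ell \leq \vep j$ be an $(r,K)$-escape time for $(f_{\la_*},\xi_n(\la))$. Then $Q'=Q_{n+\ell}(\la)$ has the following properties:
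\begin{equation}\label{next}
\begin{gathered}
Q' \neq Q, \qquad Q' \text{ is $\ka$-regular at time } n+\ell, \\
|Df_{\la'}^\ell(\xi_n(\la'))| \geq 1 \ \text{ for all } \la' \in Q' .
\end{gathered}
\end{equation}
\end{Lem}

\begin{proof}
Put $f=f_{\la_*}$, $F_i=f^i\circ\xi_n$ and $G=|DF_\ell(\la)| \geq K\ka2^j$. By (\ref{bowen}) and regularity, $\xi_n$ has an inverse branch with values in $D(\la,2^{-j-1})$ on a ball about $\xi_n(\la)$, whose radius depends only on $\ka$. Let $h$ be the branch in the definition of an escape time. By Koebe's Theorem, it maps the ball of radius $r/2$ onto a set of diameter $O(r/K)$. So for large $K$ the map $\xi_n^{-1}\circ h$ is defined and univalent on that ball. Koebe's Theorem and Cauchy's estimate now give, on the disk $\Delta=D(\la,c_1r/G)\subset D(\la,2^{-j-1})$,
\[
|DF_\ell| \geq G/2, \qquad |Df^\ell(\xi_n)| \geq K/2, \qquad |DF_i| \leq C_1G/r \quad (i \leq \ell),
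\]
with absolute constants $c_1,C_1$.

Now let the map vary with the parameter. Since $\ell \leq \vep j$, the numbers $|D\xi_{n+i}|$ and $|DF_i|$ differ on $\Delta$ by $O(2^{j/2})=o(G)$. The phase derivative changes by $O(2^{-j/2})$. So for large $j$ the same three estimates hold for the true orbits, up to a factor $2$.

By the third estimate, every dyadic square containing $\la$ of side at most $c_2\de r/G$ satisfies (\ref{bowen}) up to time $n+\ell$. By the first estimate and Cauchy's estimate on $3Q'$, we have $\side Q' \leq C_2\de/G$. Again the constants are absolute. Thus
\[
c_2\de r/(2G) \leq \side Q' \leq C_2\de/G .
\]
For small $c_0$ it follows that $Q' \subset \Delta$ and that $Q'$ is $\ka$-regular. For large $K$ we get the other two properties.
\end{proof}

\section{The free periods and proof of Theorem \ref{C}}\label{free}

Let $E$ be any set of positive measure on which $\si>0$. For each conclusion of Theorem \ref{C}, it suffices to prove it on a subset of $E$ of positive measure. We may therefore shrink $E$ freely.

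\subsection{Construction of the free periods}
Put $p_\la(t)=m(\tau_{f_\la}^{r,K}>t)$. By Proposition \ref{acip}, Lemma \ref{tail} and Egorov's Theorem, we may assume that $E$ is compact, that $f_\la$ is stochastic for $\la \in E$, and that for one $r$ and every integer $K\geq2$,
\begin{equation}\label{ui}
\sup_{\la \in E}\int_L^\infty p_\la(t)\,dt \to 0 \quad\text{as } L \to \infty .
\end{equation}
Decrease $\de$ so that $\de \leq c_0r$.

Take a density point $\la_0 \in E$. It has $(\eta,1)$-times $k$ with $\rho_k \to 0$ along which the rescaled maps converge to a non-constant map $\varphi$. Choose $|\zeta_0|<1/10$ with $D\varphi(\zeta_0) \neq 0$. Consider a dyadic square containing $\la_0+\rho_k\zeta_0$ whose side is comparable to a small fixed multiple of $\rho_k$. For large $k$ it satisfies (\ref{bowen}), at least half of it lies in $E$, and $|D\xi_k|$ times its side is at least some fixed $\ka \leq c_0\de r$. Fix $K$ as in Lemma \ref{dist}. Then take such a square, of very small side $2^{-j_0}$, as $Q_*$, and put $n_0=k$.

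We define times $n_0<n_1<\dots$ depending on $\la \in Q_*$, and write $Q^i=Q_{n_i}(\la)$. If $Q^i$ misses $E$, we stop. Otherwise let $W_i$ be the least $\ell \geq 1$ for which (\ref{next}) holds with $n=n_i$, and put $n_{i+1}=n_i+W_i$. If there is no such $\ell$, we put $W_i=\infty$ and stop. All $W_i$ left undefined are set to $0$. We call $[n_i,n_{i+1})$ the $i$th \emph{free period}.

Let $\GG_i$ be the $\si$-algebra generated by the first $i$ steps of this construction. The squares $Q^i$ are atoms of $\GG_i$. They are $\ka$-regular, and the side is at least halved at each step. Put
\[
T_i=\vep(j_0+i), \qquad p_i(t)=\inf_{\la_* \in E\cap Q^i}p_{\la_*}(t),
\]
with $p_i=0$ if $Q^i$ is undefined or misses $E$. Lemma \ref{dist} and (\ref{density}) give
\begin{equation}\label{key}
\P(W_i>t \mid \GG_i) \leq Cp_i(t) \quad\text{for } 0 \leq t \leq T_i .
\end{equation}

The function $\sup_{\la \in E}p_\la$ need not be integrable. However, the squares $Q^i$ are nested. So for each $\la$ and each $I$ there is a \emph{single} $\la_* \in E$ with $p_i \leq p_{\la_*}$ for all $i \leq I$: take it in the last of these squares that meets $E$. Consequently
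\[
\P(W_i>T_i \text{ for some } i) \leq C\,\E\sum_ip_i(T_i) \leq C\sup_{\la_* \in E}\sum_{j \geq j_0}p_{\la_*}(\vep j).
\]
By (\ref{ui}) this is less than $1/4$ for large $j_0$. So the set
\[
E'=\{\la \in E\cap Q_* : W_i \leq T_i \text{ for all } i\}
\]
has positive measure, and on it the construction never stops.

Fix $L$. Let $Y_i=W_i$ if $L<W_i \leq T_i$, and $Y_i=0$ otherwise. In the same way,
\[
\sum_i\frac{\E Y_i^2}{(j_0+i)^2}
\leq C\sup_{\la_* \in E}\sum_{j\geq1}\frac1{j^2}\int_0^{\vep j}t\,p_{\la_*}(t)\,dt
\leq C\sup_{\la_* \in E}\int_0^\infty p_{\la_*}(t)\,dt<\infty .
\]
Moreover $\E(Y_i|\GG_i) \leq e(L)$, where
\[
e(L)=C\sup_{\la_* \in E}\Bigl(Lp_{\la_*}(L)+\int_L^\infty p_{\la_*}(t)\,dt\Bigr) \to 0 \quad\text{as } L \to \infty .
\]
By the strong law for martingales, almost everywhere on $E'$,
\begin{equation}\label{long}
\limsup_{I \to \infty}\frac1I\sum_{i \leq I,\ W_i>L}W_i \leq e(L).
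\end{equation}

\subsection{Typicality}
Let $u:\hC \to [0,1]$ be Lipschitz. Apply (\ref{lln}) to $X_i=u(\xi_{n_i})$, with $X_i=0$ where $n_i$ is undefined. We have $\diam\xi_{n_i}(Q^{i+L}) \leq C2^{-L}$. Together with (\ref{density}) this shows that, almost everywhere on $E'$, every limit of the measures $\frac1I\sum_{i \leq I}\de_{\xi_{n_i}(\la)}$ is at most $Cm$.

Fix such a $\la$ which also satisfies (\ref{long}) for all integers $L$, and put $f=f_\la$. The free periods with $i \leq n$ cover $[n_0,n]$. So for every $L$, any limit $\mu'$ of the measures $\frac1n\sum_{k<n}\de_{\xi_k(\la)}$ is bounded by $C\sum_{k<L}f_*^km$ plus a measure of mass at most $e(L)$. Hence $\mu' \ll m$. Since $\mu'$ is invariant, it equals $\mu_f$.

By (\ref{next}), the product of the factors $|Df(\xi_k(\la))|$ over a free period is at least $1$, and each factor is at most $A$. Therefore
\begin{equation}\label{neg}
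\sum_{n_i \leq k<n_{i+1}}\log^-|Df(\xi_k(\la))| \leq W_i\log A .
\end{equation}
A term larger than $L\log A$ can thus only occur in a period with $W_i>L$. By (\ref{long}), the sum of such terms for $n_0 \leq k<n$ is at most $(e(L)+o(1))\,n\log A$. So $\log|Df|$ is uniformly integrable along the orbit from time $n_0$ on, and its averages converge to $\chi_f$. Hence $\xi_0(\la)$ is typical.

\subsection{Recurrence in the divergent case}
Suppose that the last assertion of Theorem \ref{C} fails on $E$. Shrinking $E$ and taking $n_0$ large, we may assume that $\dist(\xi_n,b) \geq \psi(n)$ on $E$ for all $n \geq n_0$. By (\ref{long}) there are an integer $B$ and a set $E'' \subset E'$ of positive measure on which $n_i \leq B(i+1)$ for all $i$. Call the squares $Q^i$ which meet $E''$ the squares of \emph{level} $i$. Squares of the same level are disjoint.

Let $Q$ have level $i$. By regularity, the image under $\xi_{n_i}$ of the middle half of $Q$ contains a ball of fixed radius. Since $E$ is compact and $J(f_{\la_*})=\hC$ for $\la_* \in E$, there is $M$ such that every $f_{\la_*}^M$ maps every ball of half that radius onto $\hC$. If $j_0$ is large, compactness and Hurwitz' Theorem show that the equation $\xi_{n_i+M}=b$ has a solution in $Q$. Also $|D\xi_{n_i+M}| \leq C/\side Q$ on $Q$. Hence $Q$ contains a dyadic square $\hat Q$, disjoint from $E$, of side $s_i\side Q$. Here $s_i$ is the largest power of $2$ not exceeding $\min\{1,\psi(B(i+1)+M)\}/C$. The sequence $s_i$ is non-increasing, and $\sum s_i^2=\infty$.

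Suppose that $Q'$ has level $i+t$, with $t \geq 1$, and that $\hat Q'$ meets $\hat Q$. Since $Q'$ meets $E$, it is not contained in $\hat Q$, so it contains $\hat Q$. Thus for each $t$ there is at most one such $Q'$, and its hole has area $|\hat Q'| \leq 4^{-t}|\hat Q|$. Inclusion--exclusion over the levels $i \leq I$ gives
\[
|Q_*| \geq \Bigl(1-\sum_{t \geq 1}4^{-t}\Bigr)\sum_Q|\hat Q| \geq \frac23|E''|\sum_{i \leq I}s_i^2 .
\]
This is impossible for large $I$. Theorem \ref{C} is proved. \qed

\subsection{Recurrence in the convergent case}

\begin{Prop}\label{conv}
Let $b$ be a marked point and let $\psi$ be as in Theorem \ref{B}(ii). For almost every $\la$ such that $\si(\la)>0$ and $f_\la$ is TCE, the following hold.
\begin{itemize}
\item[(a)] There is $C$ with $\dist(\xi_n(\la),\Crit(f_\la)) \geq n^{-C}$ for all large $n$.
\item[(b)] If there is $C'$ with $\dist(f_\la^k(\Crit(f_\la)),b(\la)) \geq (2k)^{-C'}$ for all $k \geq 1$, then $\dist(\xi_n(\la),b(\la)) \geq \psi(n)$ for all large $n$.
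\end{itemize}
\end{Prop}

\begin{proof}
We use the same construction. We may assume that the TCE constants are uniform on $E$. By Lemma \ref{tail} we may also assume that, for each integer $K$, the tails of $\tau^{r,K}$ and $\tau^{2r,2K}$ are at most $Ce^{-at}$ uniformly on $E$.

By (\ref{key}) and the Borel--Cantelli lemma, $W_i \leq C\log i$ for all large $i$, almost everywhere on $E'$. By (\ref{neg}), $|Df_\la(\xi_n(\la))| \geq n^{-C}$ for large $n$. This gives (a).

For (b) we take $C'$ uniform on $E$. Fix $\la_* \in E$ and write $f=f_{\la_*}$, $b_*=b(\la_*)$ and $\tau=\tau_f^{r,K}$. For $k \geq 1$ put $t_k=c_3(2k)^{-C'}$, with $c_3$ small. We claim that
\begin{equation}\label{hit}
m\{z : \tau(z)>k,\ f^k(z) \in B(b_*,s)\} \leq Ce^{-ak}(s/t_k)^2 .
\end{equation}
For $s \geq t_k$ this follows from the tail estimate. For $s<t_k$, let $V$ be a component of $f^{-k}(B(b_*,t_k))$ which meets $\{\tau>k\}$. The ball $B(b_*,t_k/c_3)$ contains no critical value of $f^k$, so $f^k$ has bounded distortion on $V$. If $c_3$ is small, the TCE condition shows that all $f^i(V)$, $i \leq k$, have diameter much smaller than $r$. A $(2r,2K)$-escape time $\ell \leq k$ for one point of $V$ would then be an $(r,K)$-escape time for all of $V$. So $V \subset \{\tau_f^{2r,2K}>k\}$, and (\ref{hit}) follows by summing over $V$.

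Now sum (\ref{hit}) over $k$. The points whose orbits visit $B(b_*,s)$ before time $\tau$ form a set of measure at most $Cs^2$. Apply this with $\la_* \in E\cap Q^i$. If $\tau(\xi_{n_i}(\la)) \leq T_i$, then $W_i \leq \tau(\xi_{n_i}(\la))$ by Lemma \ref{dist}. By (\ref{density}) and (\ref{freeze}), the conditional probability that $\dist(\xi_n,b)<\psi(n)$ at some time of the $i$th free period is therefore at most
\[
C(\psi(i)+2^{-i/2})^2+Ce^{-aT_i}.
\]
This is summable, and the Borel--Cantelli lemma gives (b).
\end{proof}

\section{Conclusion and proofs of Theorems \ref{A} and \ref{B}}

Cover the maps with simple critical points by countably many balls, in affine charts, on which the critical points are holomorphic functions. Fix such a ball, a marked critical point $c$ and a vector $e$ with Gaussian rational coordinates. Consider the maps at which $c$ has positive parameter sensitivity in the direction $e$. By Theorem \ref{C} and Fubini's Theorem, almost all of them satisfy the conclusions of Theorems \ref{A} and \ref{B}(i) for $c$. By Corollary \ref{line}, these countably many sets contain every map without critical relations for which $c$ is expanding. This proves Theorems \ref{A} and \ref{B}(i).

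Part (a) of the Corollary is now immediate. For part (c), note that every point in the Julia set of a TCE map is expanding, and that a non-hyperbolic TCE map has a critical point in its Julia set. By Theorem \ref{A}, almost every such map has $J(f)=\hC$. So all its critical points are expanding, and hence typical. In the absence of critical relations, every critical value then has Lyapunov exponent $\chi_f>0$.

By the same use of Fubini's Theorem, Proposition \ref{conv}(a) applies to all critical points of almost every non-hyperbolic TCE map. As there are no critical relations, the hypothesis of Proposition \ref{conv}(b) then holds with $b=c'$ for every critical point $c'$. One more application of Fubini's Theorem gives Theorem \ref{B}(ii).

It remains to prove part (b) of the Corollary. Almost every map has no parabolic cycle, since such maps lie in countably many algebraic sets which do not contain $z^d$. Let $U\supset\Omega(f)$ be open and put $Y=J(f)\setminus U$. By Ma\~n\'e's Theorem \cite{Ma} and compactness, there are $t>0$ and $N$ such that, for $x \in Y$ and $k \geq 0$, every component of $f^{-k}(B(x,t))$ has diameter at most $\de$ and is mapped by $f^k$ with degree at most $N$. If $\de$ is small, these components are simply connected.

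Suppose that $x=f^k(c) \in Y$, and let $V$ be the component containing $c$. Put $s=\dist(c,\partial V)$, so that $s \leq r_k(c)$. In a Riemann coordinate centered at $c$, the map $f^k|_V$ is a Blaschke product of degree at most $N$. By Koebe's Theorem there is therefore $t'>0$, independent of $k$, such that $f^k(B(c,s/2))$ contains $B(x,t')$. There is also $M$ such that $f^M(B(x,t')) \supset J(f)$ for all $x \in J(f)$. We may assume that $2\de<\diam J(f)$, and then
\[
r_{k+M}(c) \leq s/2 \leq r_k(c)/2 .
\]
So if the orbit of $c$ visits $Y$ with positive upper density, then $c$ is expanding. For almost every $f$, Theorem \ref{A} then gives $\om(c)=\hC$. Hence $\Omega(f)=\hC$ and $Y$ is empty, a contradiction. The Corollary is proved.

\end{document}
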